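\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathsf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{Constructive $\phi^4_4$ theory at negative and complex coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We remove the ultraviolet and volume cutoffs of the massive Euclidean $\phi^4$ theory on $\R^4$, for small couplings in any sector $\epsilon<\arg\lambda<3\pi/2-\epsilon$. The limit is Euclidean invariant, exponentially clustering, asymptotically free and not Gaussian. It is the Borel sum of its renormalized perturbation series.
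\end{abstract}

\section{Introduction}

The perturbation series of $\phi^4_4$ can be renormalized to all orders, and a basic question of constructive field theory is whether a functional integral lies behind it. Magnen and Rivasseau \cite{MR} gave a short construction of one renormalization group (RG) slice of this model, with Borel summability and decay estimates uniform in the slice. They left the multiscale theory as a program. Here we put all the slices together.

At positive bare coupling the lattice model has only Gaussian continuum limits \cite{ADC}, and the known constructions keep the ultraviolet cutoff \cite{GK1,FMRS}. Symanzik observed that the model is asymptotically free at negative coupling \cite{Sym}. The potential is then unbounded below, so the functional integral has to be defined by analytic continuation. This way around triviality is still being discussed \cite{Rom}; see also \cite{Rag}.

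Rigorous results have concerned simplified models. The planar theory was constructed and shown to be Borel summable by 't Hooft and Rivasseau \cite{tH,Riv}. The closest work to ours is that of Gaw\c edzki and Kupiainen \cite{GK2}. They constructed the negative coupling theory with a hierarchical propagator and proved that perturbation theory is asymptotic to it. They also stated that their analysis can be extended to the usual propagator, but we know of no published proof. For the full renormalized series, the Borel transform is known to exist in a disk \cite{dCR,DFR,Kop}. We know of no proof that it is summable in any direction.

In this paper we construct the theory with the usual propagator on all of $\R^4$, and we prove Borel summability. The renormalized coupling may be negative, and its argument may also be as close to zero as we wish. The bare action contains only $\phi^4$ and $\phi^2$.

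The proof uses polymer expansions rather than the loop vertex expansion of \cite{MR}. Its framework is the finite range RG of Brydges and his collaborators \cite{BY,BMS,BS}, with activities analytic in the field as in \cite{GK1,GK2}. From these works we take the field scale $|\lambda|^{-1/4}$, the distinction between small and large sets, regulators which ignore affine fields, and the use of the quartic decay to dominate large fields. The treatment of the flow is in the spirit of \cite{BBS}.

We add two ingredients. First, we put part of the phase of $\lambda$ into the covariance, and give each Gaussian mode its own contour. The resulting complex measure has total variation close to one per unit volume, and lives on fields with bounded imaginary part. Second, we cut the contours off at $\sqrt n$ standard deviations and keep $n$ scales. This approximates the theory within $e^{-cn}$ by functions holomorphic in a full disk $|\lambda|<c/n$, and Borel summability follows from such approximations.

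\section{The model and its continuum limit}

Fix $m>0$. Let $h$ be real and even, with a smooth Fourier transform supported in $[-1/8,1/8]$, and with $\int_0^\infty sh(s)^2ds=1$. Put $E=(-\nabla^2+m^2)^{1/2}$ and
\begin{equation}
C_\Lambda=\int_{1/\Lambda}^\infty s\,h(sE)^2\,ds,\qquad C=C_\infty=(-\nabla^2+m^2)^{-1}.
\end{equation}
The kernel $w_s$ of $h(sE)$ is smooth, and by finite propagation speed it is supported in $|x|\le s/8$ \cite{Bau}.

A \emph{block} is a closed unit cube of the lattice $\mathbb Z^4$. We write $\|\psi\|_X$ for the $C^3$ norm on $X$, and $\|f\|_1=\sum_B\|f\|_B$ for the sum over blocks. Since $C-C_\Lambda$ has $L^1$ norm $O(\Lambda^{-2})$, we have $C_\Lambda f\to Cf$ in this norm. On the torus $\T_\ell$ of integer side $\ell\ge100$, with $f$ periodized, let
\begin{equation}\label{Z}
Z_{\Lambda,\ell}(\lambda_b,\mu_b;f)=\int d\mu_{C_\Lambda}(\phi)\,
e^{\phi(f)-\int(\lambda_b\phi^4+\mu_b\phi^2)},\qquad \Re\lambda_b>0 .
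\end{equation}
We show in Section \ref{gauss} that $Z$ continues analytically to $|\arg\lambda_b|<3\pi/2$.

\begin{theorem}\label{main}
Let $0<\epsilon<\pi/4$. There are an integer $L$, a radius $r>0$, and holomorphic functions $\lambda_b^J,\mu_b^J$ $(J\ge1)$ on
\[
\Sigma=\{0<|\lambda|<r,\ \epsilon<\arg\lambda<3\pi/2-\epsilon\}
\]
such that the limit
\[
W(\lambda;f)=\lim_{J,\ell\to\infty}\log
\frac{Z_{L^J,\ell}(\lambda_b^J,\mu_b^J;f)}{Z_{L^J,\ell}(\lambda_b^J,\mu_b^J;0)}
\]
exists and is holomorphic for $\lambda\in\Sigma$, $\|f\|_1<1$. As $J\to\infty$, we have $\arg\lambda_b^J\to\pi$ and $\lambda_b^J\log L^J\to-2\pi^2/9$.

The connected functions $S_k=D^k_fW|_{f=0}$ are Euclidean invariant and satisfy
\begin{gather}
|S_k(f_1,\dots,f_k)|\le O_k(1)\sum_{B_1,\dots,B_k}e^{-c\diam(B_1\cup\dots\cup B_k)}\prod_i\|f_i\|_{B_i},\label{decay}\\
S_4(f_1,\dots,f_4)=-24\lambda\int_{\R^4}\prod_{i=1}^4Cf_i+O(\lambda^2).\label{four}
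\end{gather}
In particular the limit is not Gaussian.
\end{theorem}

\begin{theorem}\label{borel}
There are coefficients $W_k(f)$ such that, for all $N$, $\lambda\in\Sigma$ and $\|f\|_1<1$,
\begin{equation}\label{gevrey}
\Big|W(\lambda;f)-\sum_{k<N}W_k(f)\lambda^k\Big|\le O(1)^{N+1}N!\,|\lambda|^N .
\end{equation}
They are the coefficients of renormalized perturbation theory, in the following sense. There are real formal series $\hat\lambda_J=\lambda+O(\lambda^2)$, $\hat a_J=O(\lambda)$ and $\hat\mu_J=O(\lambda)$ such that the connected Feynman series on $\R^4$, with propagator $C_{L^J}$ and interaction
$\int(\hat\lambda_J\phi^4+\hat a_J(\nabla\phi)^2+\hat\mu_J\phi^2)$,
converges order by order to $\sum W_k\lambda^k$.
\end{theorem}

The opening of $\Sigma$ exceeds $\pi$, so Watson's theorem \cite{Bal} applies. The Borel transform $\sum W_ku^k/k!$ continues to the sector $\pi/2+\epsilon<\arg u<\pi-\epsilon$, with an exponential bound along each ray, and $W$ is its Laplace transform. Moreover $W$ is the only holomorphic function on $\Sigma$ which satisfies \eqref{gevrey}.

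Throughout, $O(1)$ and $c$ denote large and small positive constants. They may depend on $\epsilon,m,h$, but never on $J$, $\ell$, $\lambda$, or the parameter $n$ introduced below.

\section{Gaussian integrals with complex variance}\label{gauss}

We need two kinds of Gaussian fields. The first is the \emph{slice field}, with covariance $\Gamma=\int_{1/L}^1sh(sE)^2ds$ and some mass $m'\le m$. It is the convolution of $\sqrt s\,w_s$ with a white noise on $[1/L,1]\times\R^4$. Cut $\R^4$ into \emph{cells} $\alpha$ of side $1/2$, and expand the noise over each cell in products of Legendre polynomials. This gives
\begin{equation}\label{modes}
\zeta=\sum_\alpha\zeta_\alpha,\qquad
\zeta_\alpha=\sum_{k\in\mathbb N^5}\sigma_{\alpha k}e_{\alpha k},\qquad
\|e_{\alpha k}\|_B\le O_N(1)\langle k\rangle^{-N}e^{-4\delta d(B,\alpha)}
\end{equation}
for all $N$ and some $\delta>0$. Here $\langle k\rangle=1+|k|$, the $e_{\alpha k}$ are real, and the $\sigma_{\alpha k}$ are independent standard Gaussians. The function $e_{\alpha k}$ is supported within $1/8$ of $\alpha$. Hence the fields in two blocks which do not touch depend on different cells.

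The second is the \emph{last field}, with covariance $C_1=\Xi(E)/E^2$, where $\Xi(x)=1-\int_0^xsh(s)^2ds$. The function $\Xi$ is entire of exponential type, and on $\R$ it is nonnegative and rapidly decreasing. By Akhiezer's theorem \cite[Theorem 7.5.1]{Boas}, $\Xi=h_1^2+h_2^2$ with $h_i$ real entire of exponential type. The $h_i$ decrease rapidly on $\R$, hence in horizontal strips. So the kernels of $h_i(E)/E$ are smooth and decay exponentially with their derivatives. Expanding two white noises, we obtain \eqref{modes} again, now without compact support. On a torus we periodize the $e_{\alpha k}$.

Put $|\sigma|_\alpha^2=\sum_k\langle k\rangle^{-6}|\sigma_{\alpha k}|^2$. For both fields
\begin{equation}\label{cell}
\|\zeta_\alpha\|_B\le O(1)|\sigma|_\alpha e^{-4\delta d(B,\alpha)}.
\end{equation}

We now give the $\sigma_{\alpha k}$ a complex variance $t$. Fix $\theta_0<\pi/2$. For a large integer $n\ge n_0$ put $R_k=\sqrt n\,\langle k\rangle$, and define two product expectations.
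\begin{itemize}
\item The \emph{true} expectation $\E_t$ is defined for $|\arg t|\le\theta_0$. It integrates $\sigma_{\alpha k}$ against $(2\pi t)^{-1/2}e^{-\sigma^2/2t}d\sigma$, along the segment $\sqrt t\,[-R_k,R_k]$ continued by two horizontal half-lines.
\item The \emph{truncated} expectation $\E^n_t$ is defined for all complex $t$. It takes $\sigma_{\alpha k}$ to be $\sqrt t$ times a standard Gaussian conditioned to lie in $[-R_k,R_k]$.
\end{itemize}
Both have total mass one, and both are invariant under $\zeta\to-\zeta$ and the lattice symmetries. Put
\[
\rho=n^{1/4},\qquad \tau_n=c_1n^{-1/2},
\]
where $c_1$ is a small constant which we may decrease later.

\begin{lemma}\label{measure}
There is $c_0>0$ such that the following holds for $\E,\E'\in\{\E_t,\E^n_t,\E_t^{n+1}\}$.
\begin{itemize}
\item[(a)] If $|t|\le\tau_n$, then $|\Im\zeta|\le\rho$ on the support of $\E$. The same is true of any partial sum of the $\zeta_\alpha$.
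\item[(b)] Let $F$ depend on a finite set $T$ of cells, with $|F|\le\exp(c_0\sum_T|\sigma|_\alpha^2/|t|)$. Then
\[
|\E F|\le1.001^{|T|},\qquad|\E F-\E'F|\le O(e^{-cn})\,1.001^{|T|}.
\]
\item[(c)] Let $F$ be an entire function of $\zeta$ on a torus or a finite union of blocks. Suppose that on each tube $|\Im\zeta|\le R$ it is bounded by a multiple of $\exp(c_0\sum_T|\sigma|^2_\alpha/2|t|)$. Then $\E_tF$ is independent of $n$, is holomorphic in $t$, and is the Gaussian expectation when $t>0$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $|\Im\sigma_{\alpha k}|\le2|t|^{1/2}R_k$, so $|\Im\zeta|\le O(1)(n|t|)^{1/2}$. This gives (a).

On the half-lines, $\arg\sigma^2$ lies between $0$ and $\arg t$, so $\Re(\sigma^2/t)\ge\cos\theta_0\,|\sigma|^2/|t|$. Weight one mode by $\exp(c_0\langle k\rangle^{-6}|\sigma|^2/|t|)$. Its total variation is then at most $1+O(c_0\langle k\rangle^{-6})+O(e^{-cR_k^2})$, and two of the laws differ by $O(e^{-cR_k^2})$. For $c_0$ small and $n_0$ large, the product over $k$ is at most $1.0005$. So the product measures exist, and (b) follows by changing one factor at a time.

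If only finitely many modes are kept, the contours can be moved to the real axis, and (c) is clear. The general case follows by dominated convergence and Vitali's theorem.
\end{proof}

The field in \eqref{Z} with $\Lambda=L^J$ is the sum of the last field and $J$ rescaled slice fields. Shift it by $C_\Lambda f$ and set $\psi=\sqrt t\,\phi$. For $t>0$ we get
\begin{equation}\label{cont}
Z_{\Lambda,\ell}(gt^2,\nu t;f)=e^{\langle f,C_\Lambda f\rangle/2}\,
\E_t\,e^{-\int(g\psi^4+\nu\psi^2)},\qquad\psi=\zeta+\sqrt t\,C_\Lambda f,
\end{equation}
where $\zeta$ is the total field. For $\Re g>0$ the integrand is bounded on tubes. Since $\theta_0$ is arbitrary, the right side is holomorphic for $\Re t>0$, $\Re g>0$. It is invariant under $(t,g,\nu)\to(st,g/s^2,\nu/s)$ for $s>0$. It therefore continues $Z$ to $|\arg\lambda_b|<3\pi/2$. From now on $\theta_0=\pi/2-\epsilon/8$.

\section{One renormalization group step}

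In the variable $\psi$ the small parameter is $t$, and $g=\lambda/t^2$ is of order one. It will stay in a bounded convex open set $G$, depending only on $\epsilon$, whose closure lies in $\Re g>0$. Put
\[
V(B,\psi)=\int_B\big(g\psi^4+z(\nabla\psi)^2+\nu\psi^2\big),\qquad I(B)=e^{-V(B)}.
\]
A \emph{polymer} $X$ is a finite set of $|X|$ blocks, identified with their union, and $I^X=\prod_{B\in X}I(B)$. It is \emph{small} if it is connected and $|X|\le16$. An \emph{activity} assigns to each connected $X$ an even entire function $K(X,\psi)$ of the complex $C^3$ field on $X$. We extend it multiplicatively over connected components, and on a torus $\T$ we put
\[
I\circ K=\sum_XI^{\T\setminus X}K(X).
\]
We treat all volumes at once. An activity is given on $\R^4$, where it is invariant under the lattice symmetries, and on every $\T_\ell$. It has the same value on $\T_\ell$ as on $\R^4$ when $X$ fits in a cube of side $\ell/2$.

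\subsection{Norms}

By homogeneity and compactness there are $b_0,b_1>0$ such that, for $g$ near $\bar G$,
\begin{equation}\label{stab}
\Re(g\psi^4)\ge2b_0|\psi|^4-b_1|\Im\psi|^4 .
\end{equation}
Let $M_B=\sup_B|\Im\psi|$, and let $D_B$ be the supremum on $B$ of the second and third derivatives of $\psi$. Comparing $\psi$ with an affine function gives, for any cube $B'\subset B$ of side $1/4$,
\begin{equation}\label{sob}
\|\psi\|_B\le O(1)\big(\|\psi\|_{L^4(B')}+D_B\big).
\end{equation}
Define two weights,
\begin{align*}
\omega_B&=D_B^2+27b_1\big[(M_B-1)_+^4+M_B^6/\rho^2\big],\\
\omega^\flat_B&=D_B^2/8+\max\big\{27b_1\big[(M_B-L)_+^4+M_B^6/(L\rho)^2\big],\ b_1M_B^4\big\},
\end{align*}
and write $\omega_X,\omega_X^\flat$ for their sums over $X$. There is a constant $b_2$, independent of $L\ge23$ and of $n$, such that for $\|\chi\|_B\le1$ and $|\Im\zeta|\le\rho$,
\begin{equation}\label{shift}
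\begin{split}
\omega_B^\flat(\psi+\chi+\zeta)&\le\omega_B(\psi)+b_2(1+\rho^2\|\zeta\|_B^2),\\
\omega_B(\chi+\zeta)&\le b_2(1+\rho^2\|\zeta\|_B^2).
\end{split}
\end{equation}
To see this, put $u=(M_B(\psi)-1)_+$ and $v=\sup_B|\Im\zeta|\le\min(\rho,\|\zeta\|_B)$. Then use
\begin{gather*}
(u+v)^4\le u^4+u^6/2\rho^2+128\rho^2v^2,\qquad(u+2+v)^4\le27(u^4+16+v^4),\\
(M_B+1+v)^6\le243(M_B^6+1+v^6).
\end{gather*}

For a large constant $A$ let $\cA(X)=A^{(|X|-16)_+}$. With suprema over all fields and all connected $X$, put
\[
\|K\|=\sup\cA(X)e^{-\omega_X}|K(X)|,\qquad
\|K\|_\flat=\sup\cA(X)(4e^{b_2})^{|X|}e^{-\omega_X^\flat}|K(X)|.
\]
By \eqref{shift}, $\|K\|\le\|K\|_\flat$. The first norm defines a Banach space $\cB_n$, and it increases with $n$.

\subsection{The map}

Write $x=(p,\xi)$ with $p=(g,z)$ and $\xi=(\nu,K)$. Let $\psi_L=L^{-1}\psi(\cdot/L)$, and let $\zeta$ be a slice field of mass $m'$.

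\begin{lemma}\label{step}
Choose $L$ and then $A$ large, and then $\epsilon_1$ and $c_1$ small. For $|t|\le\tau_n$, each of $\E=\E_t,\E_t^n,\E_t^{n+1}$ determines a map $x\mapsto x'$, denoted $R_t,R_t^n,R_t^{n+1}$ respectively. These maps are bounded and holomorphic in $(t,x)$ for $g\in G$ and $|z|,|\nu|,\|K\|<\epsilon_1$. The following hold in $\cB_n$, uniformly in $n$.
\begin{itemize}
\item[(i)] For $\psi$ on $\T_\ell$, we have $\E(I\circ K)((\psi+\zeta)_L)=\mathrm{const}\cdot(I'\circ K')(\psi)$, with a nonzero constant.
\item[(ii)] We have $(g',z',\nu')=(g+\delta g,z+\delta z,L^2(\nu+\delta\nu))$. The increments are independent of $t$ and $m'$, linear in $K$, and bounded by $b_3\|K\|$. At $t=0$, $K=0$ we have $K'=0$ and $\|\partial_KK'\|\le1/200$.
\item[(iii)] There are bounded holomorphic maps $R_{(k)}$ such that
$R_t=\sum_{k<N}t^kR_{(k)}+O_N(|t|^N)$. The same holds for $R^n_t$, with the coefficients $k\ge1$ changed by $O_k(e^{-cn})$.
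\item[(iv)] Both $R_t-R_t^n$ and $R_t^{n+1}-R_t^n$ are $O(e^{-cn})$. The maps $R^n_t$ and $R_{(k)}$ are Lipschitz in $m'^2$.
\end{itemize}
\end{lemma}

\begin{proof}
We call the blocks $\Delta$ before rescaling and $B$ after it. Until $L$ is chosen, $O(1)$ is independent of $L$ and $A$.

\emph{Extraction.} Let $\delta V(\Delta)=\int_\Delta(\delta e+\delta g\,\psi^4+\delta z(\nabla\psi)^2+\delta\nu\,\psi^2)$. For $\Delta\notin X$ put
\[
\delta V_X(\Delta)=\delta V(\Delta)+\delta b\sum_{F}\int_F\partial_{\rm out}(\psi^2),
\]
where $F$ runs over the faces of $\Delta$ not shared with $X$, and $\partial_{\rm out}$ is the outward derivative. The face terms cancel in pairs when summed over $\Delta\notin X$. Put
\[
Q_\Delta=\delta V_\emptyset(\Delta)+\sum_{X\ni\Delta,\ X\text{ small}}|X|^{-1}K(X)/I^X .
\]
This depends on the field in the cube $\Delta^*$ of side $33$ centered on $\Delta$.

Take the center of $\Delta$ as origin. Evaluate the last sum on the field $s\,\pi(s\,\cdot)$, with $\pi$ a quadratic polynomial, and expand to order $s^4$. By evenness and cubic symmetry, the result is a combination of
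\[
1,\quad s^2\pi^2,\quad s^4\pi^4,\quad s^4(\nabla\pi)^2,\quad s^4\pi\nabla^2\pi,
\]
evaluated at the origin. The five terms of $\delta V_\emptyset$ map onto these by an invertible triangular matrix. We fix their coefficients by requiring $Q_\Delta(s\pi(s\,\cdot))=O(s^5)$. The coefficients are linear in $K$, and they are $O(\|K\|)$ by Cauchy's estimate on $\|\psi\|_{\Delta^*}\le1$. This defines the new couplings in (ii).

\emph{Reblocking.} Put $\tilde I=Ie^{-\delta V}$ and expand
\[
I^{\T\setminus X}=\tilde I^{\T\setminus X}\prod_{\Delta\notin X}\big[1+(e^{\delta V_X(\Delta)}-1)\big].
\]
In each small component $X_i$ of $X$ mark one block, with weight $1/|X_i|$. A term of $I\circ K$ is now a collection of \emph{objects} of three kinds:
\begin{itemize}
\item a block $\Delta$ carrying $e^{\delta V_X(\Delta)}-1$, with support $\Delta^*$;
\item a small component with marked block $\Delta$, with support $\Delta^*$;
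\item a large component, which is its own support.
\end{itemize}
The \emph{closure} of an object is the smallest polymer $U$ such that $LU$ contains its support. Collect the terms whose closures have union $U$, keep only their factors inside $LU$, multiply by $e^{\delta eL^4|U|}$, and evaluate at $\psi_L$. Call the result $K^\flat(U,\psi)$.

Objects whose supports do not touch impose no constraint on each other. So $K^\flat$ factorizes over components, and
\begin{equation}\label{reblock}
(I\circ K)(\psi_L)=e^{-\delta eL^4\ell^4}(I'\circ K^\flat)(\psi).
\end{equation}

By \eqref{sob}, $|\delta V_X(\Delta)|\le O(\|K\|)(1+\int_\Delta|\psi|^4+D_\Delta^2)$, and the $z$ and $\nu$ terms obey similar bounds. With \eqref{stab} this gives
\begin{equation}\label{Ibound}
\begin{split}
|I(\Delta)|,\ |\tilde I(\Delta)|&\le e^{O(\epsilon_1)(1+D_\Delta^2)+b_1M_\Delta^4-b_0\int_\Delta|\psi|^4},\\
|\tilde I(\Delta)(e^{\delta V_X(\Delta)}-1)|&\le O(\|K\|)\,e^{D_\Delta^2+b_1M_\Delta^4}.
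\end{split}
\end{equation}
For $\Delta\subset LB$ we have $M_\Delta(\psi_L)\le M_B/L$ and $D_\Delta(\psi_L)\le D_B/L^3$. Each of these $L^4$ blocks carries either $\omega_\Delta$ or at most $D_\Delta^2+b_1M_\Delta^4$ in the exponent. Their sum is therefore at most $\omega_B^\flat-D_B^2/16$. We shall take $\epsilon_1$ so small that $e^{O(\epsilon_1)L^4}\le2$.

\emph{The linear part on small sets.} At first order in $K$, the first two kinds of objects give $\sum_\Delta(I^{LU}Q_\Delta)(\psi_L)$. The sum is over the $\Delta$ for which $\Delta^*$ has closure $U$, so $|U|\le16$.

Put $N=1+\|\psi\|_U$. Taylor's formula at the center of $\Delta/L$ gives
\[
\psi_L=s\,\pi(s\,\cdot)+s^4\eta\quad\text{on }\Delta^*,\qquad s=1/L,
\]
where $\|\eta\|_{\Delta^*}$ and the coefficients of $\pi$ are $O(N)$. Now regard $s$ as a complex variable. Since $Q_\Delta$ is even, $\eta$ first enters at order $s^5$, so $Q_\Delta$ still vanishes to fifth order. It is $O(\|K\|)$ for $|s|\le c/N$. By the Schwarz lemma, $|Q_\Delta(\psi_L)|\le O(\|K\|)(N/L)^5$ when $N\le cL$. When $N>cL$ we use \eqref{Ibound} and the norm of $K$ directly. In both cases
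\[
|(I^{LU}Q_\Delta)(\psi_L)|\le O(\|K\|)\frac{N^5}{L^5}
\exp\Big(\omega_U^\flat-\sum_{B\in U}\frac{D_B^2}{16}-b_0\int_{U\setminus L^{-1}\Delta^*}|\psi|^4\Big).
\]
By \eqref{sob}, the negative terms absorb $N^5$. There are at most $16L^4$ choices of $\Delta$. So this part has $\flat$-norm $O(\|K\|/L)$, which is at most $\|K\|/400$ for a suitable $L\ge1088$.

\emph{The linear part on large sets.} A connected set of $q$ blocks is covered by a walk of fewer than $2q$ blocks. Any $L$ consecutive blocks of the walk have a closure of size at most $16$. So the closure of the set satisfies
\begin{equation}\label{geom}
|U|\le\min(q,\,16+32q/L).
\end{equation}
For $q\ge17$ this gives $\cA(U)/\cA(X)\le A^{-q/34}$. At most $L^4O(1)^q$ connected sets of size $q$ have a given closure. So this part has $\flat$-norm at most $L^4\sum_{q\ge17}O(1)^qA^{-q/34}\|K\|$, which is at most $\|K\|/400$ for large $A$. From now on constants may depend on $L$ and $A$.

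\emph{The whole of $K^\flat$.} Give an object $o$ the weight $w(o)=O(\|K\|)$, divided by $\cA(X)$ if it is a large component $X$. Let $\bar o$ be its closure. Since $|U|\le\sum_o|\bar o|$,
\[
\cA(U)(4e^{b_2})^{|U|}e^{-\omega_U^\flat}|K^\flat(U)|
\le e^{-|U|}\prod_{\bar o\subset U}\big[1+w(o)(8e^{b_2+1}A)^{|\bar o|}\big].
\]
By \eqref{geom} the product is at most $e^{O(\|K\|)|U|}$. Hence $\|K^\flat\|_\flat\le1$ for small $\epsilon_1$.

\emph{Integration.} Define $K'(U,\psi)=\E F(\zeta)$, where
\[
F(\zeta)=\sum_{Y\subset U}K^\flat(Y,\psi+\zeta)\prod_{B\in U\setminus Y}\big[I'(B,\psi+\zeta)-I'(B,\psi)\big].
\]
Different components of $U$ use different cells, so $K'$ factorizes. It is an activity, and (i) follows from \eqref{reblock}. At $t=0$ we have $K'=K^\flat$, which completes (ii).

We have $|I'(B)|\le2e^{\omega_B^\flat}$. By \eqref{shift} and the Schwarz lemma, each bracket is at most $O(\|\zeta\|_B)\exp(\omega_B(\psi)+b_2\rho^2\|\zeta\|_B^2)$. If $U$ is connected and $Y\ne U$, then $Y$ has at most $80|U\setminus Y|$ components $Y_i$. Hence $\cA(U)\le O(1)^{|U\setminus Y|}\prod\cA(Y_i)$, and
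\begin{align*}
\cA(U)e^{-\omega_U(\psi)}|F(\zeta)|&\le\prod_{B\in U}\Big(\frac14+O(\|\zeta\|_B)\Big)e^{b_2\rho^2\|\zeta\|_B^2}\\
&\le3^{-|U|}\exp\Big(O(\rho^2)\sum_{B\in U}\|\zeta\|_B^2\Big).
\end{align*}
If $\|\zeta\|_U\le c$, we can treat $\zeta$ as $\chi$ in \eqref{shift}, and the bound is just $3^{-|U|}$. By Cauchy's estimate, the Taylor remainder of $F$ of order $2N$ therefore obeys the displayed bound multiplied by $O_N(\|\zeta\|_U^{2N})$.

The function $F$ depends on at most $256|U|$ cells, and $\rho^2\le c_1/|t|$. So \eqref{cell} and Lemma \ref{measure}(b) apply when $c_1$ is small. They bound $K'$, they bound the expected remainder by $O_N(|t|^N)$, and they give the differences in (iv). Odd Taylor terms have expectation zero, and the term of degree $2k$ gives $t^k$ times a Gaussian, or truncated Gaussian, moment. This proves (iii).

Pointwise holomorphy and these bounds give holomorphy in norm. Finally, the modes $e_{\alpha k}$ are entire in $m'^2$, and the bounds on $R_t^n$ and $R_{(k)}$ remain valid for complex modes. Cauchy's estimate gives the Lipschitz property.
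\end{proof}

\section{The flow}

\subsection{The beta function}

The maps commute with the change of units
\[
\mathcal S_s(g,z,\nu,K,t)=(g/s^4,\ z/s^2,\ \nu/s^2,\ K(\cdot,\psi/s),\ s^2t),\qquad s>0 .
\]
For $s\ge1$ this does not increase $\|K\|$. It preserves the physical couplings
\[
\lambda=gt^2,\qquad a=zt .
\]

Give $g$ weight $2$ and $z$ weight $1$. Consider a series $x=(p,0)+O(t)$ whose coefficients depend on $p$. We call it \emph{graded} if the coefficient of $t^k$ is a polynomial in $p$, of weight $k+2$ in the $g$ component, $k+1$ in the $z$ and $\nu$ components, and $k+d$ in the part of $K$ of degree $2d$ in $\psi$. Our maps are built from products, exponentials, Taylor coefficients and moments, and each pair of $\zeta$'s brings one $t$. So they send graded series to graded series.

Put $|\xi|=\max(|\nu|/200b_3,\|K\|)$ and $\beta=9\log L/2\pi^2$.

\begin{lemma}\label{normal}
There are holomorphic functions $H_1(p),H_2(p)$ such that $y=\xi-tH_1-t^2H_2$ transforms like $\xi$ under $\mathcal S_s$, and such that the following holds. Let $\tau$ and $|y|$ be small, let $|t|\le\tau$ and $|z|\le\tau^{2/3}$, and let $g$ lie in a compact subset of $G$. Then under $R_t$,
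\begin{gather}
|g'-g+\beta t^2g^2|+|z'-z|\le O(\tau^3+|y|),\label{nf1}\\
\|y'^K\|+\frac{|L^{-2}y'^\nu-y^\nu|}{200b_3}\le\frac{|y|}{50}+O(\tau^3+\tau m'^2).\label{nf2}
\end{gather}
The same holds for $R^n_t$ if $e^{-cn}\le\tau^3$. All bounds, including those on $H_1,H_2$, are uniform in $n$.
\end{lemma}

\begin{proof}
Take $m'=0$. We look for formal series $H=\sum_{k\ge1}t^kH_k(p)$ and $P=p+O(t)$ such that
\[
R_t(p,H(p))=(P(p),H(P(p))).
\]
At order $t^k$ this reads $(1-\mathcal L)H_k=$ known terms, where $\mathcal L=\partial_\xi\xi'$ at $t=0$, $\xi=0$. By Lemma \ref{step}(ii), $\mathcal L$ is triangular. Its diagonal entries are $L^2$ and an operator of norm at most $1/200$. So a Neumann series gives a unique solution. Polynomials of a fixed weight form a finite dimensional space, so the solution is graded.

The grading lets us put $t=1$ and expand in the total degree in $(g,z)$ instead. We claim that, for some constant $\gamma$,
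\begin{equation}\label{second}
P(g,z)=(g-\beta g^2,\ z-\gamma g^2)+\text{terms of degree at least three}.
\end{equation}

At first order the source in the equation for $K$ lives on single blocks, and equals $-6g\Gamma(0)\int_B\psi^2$ plus a constant. For such a $K$ we have $Q_\Delta=0$, so it is the first order solution, and $P=p$ to first order. Also $\nu=L^2(\nu+6g\Gamma(0))$. Hence, up to a constant, the first order part of $\cV(p)=-\log I\circ K$ is
\[
\cV^{(1)}=\int\Big(g\psi^4+z(\nabla\psi)^2-\frac{6g\Gamma(0)}{L^2-1}\psi^2\Big).
\]
The second order part $\cV^{(2)}$ is a sum of lattice translates of a polynomial in $\psi$ with bounded support. Indeed, only polymers with at most $32$ blocks arise at this order.

For such a functional, consider its value per unit volume. Let $\mathsf g$ be the coefficient of $u^4$ at the constant field $\psi=u$. Let $\mathsf z$ be twice the coefficient of $u^2q^2$ at $\psi=u\cos(q\cdot x)$. Both are invariant under $\psi\to\psi_L$. If $P^{(2)}$ is the quadratic part of $P$, then the second order part of $\cV(P^N(p))$ has $(\mathsf g,\mathsf z)=NP^{(2)}(p)+O(1)$.

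By Lemma \ref{step}(i), the same second order part is a rescaling of
\[
\E_{\Gamma_N}\cV^{(2)}-\tfrac12\operatorname{Var}_{\Gamma_N}\cV^{(1)},\qquad
\Gamma_N=\int_1^{L^N}sh(sE)^2ds .
\]
The first term contributes $O(1)$, since $\Gamma_N$ and its derivatives are uniformly bounded.

In the second term, $\cV^{(1)}$ is Wick ordered for $\Gamma_N$ up to a mass term $O(gL^{-2N})$. Since $\int\Gamma_N=O(L^{2N})$, this mass term contributes $O(1)$ to $\mathsf g$ and to the $gz$ part of $\mathsf z$. The remaining $gz$ and $z^2$ graphs contribute nothing: the quartic one vanishes on constant fields, and the quadratic ones are independent of $q$ and $O(q^4)$ respectively. The bubble contributes $-36g^2\int\Gamma_N^2$ to $\mathsf g$, and $\int\Gamma_N^2=N\log L/8\pi^2+O(1)$. Dividing by $N\to\infty$ proves \eqref{second}.

Now restore $t$. By \eqref{second} and the grading, the terms of order $t$ and $t^2$ in $P-p$ are $-\beta t^2g^2$ and multiples of $tz^3$, $t^2gz^2$, $t^2z^3$, $t^2z^4$. The latter are $O(\tau^3)$. With Lemma \ref{step}(iii) and (iv), this gives \eqref{nf1} and \eqref{nf2} at $y=0$. The dependence on $y$ follows from Lemma \ref{step}(ii), since by Cauchy's estimate the derivative of the map is close to its value at $t=0$, $\xi=0$.
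\end{proof}

\subsection{The ultraviolet limit of the trajectory}

Let $\Omega$ be the set of $(t,g)$ with $|t|$ small and
\[
\frac\pi2+\frac\epsilon4<2\arg t<\pi-\frac\epsilon4,\qquad
|\arg g|<\frac\pi2-\frac\epsilon4,\qquad\frac12<|g|<2 .
\]
Every $\lambda\in\Sigma$ equals $gt^2$ for such a pair: take $2\arg t=\pi/2+\frac13\arg\lambda$. At scale $j$ we use the variance $t_j$ defined by
\[
\arg t_j=\arg t,\qquad|t_j|=\min\big(|t|,(\beta j)^{-1/2}\big).
\]
Along the one loop flow $1/\lambda_j=1/\lambda-\beta j$ we then have
\begin{equation}\label{cone}
\frac1{g_j}=\frac{r_j}{g}+r_j'\,(-e^{2i\arg t}),\qquad r_j,r_j'\ge0,\quad\max(r_j,r_j')=1 .
\end{equation}
Both $1/g$ and $-e^{2i\arg t}$ have positive real part. So $g_j$ stays in a compact subset $G_0$ of the right half-plane, which does not depend on $L$. This is the reason why the potential stays stable at every scale. We take for $G$ a convex neighborhood of $G_0$.

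A \emph{trajectory} is a sequence with $x_j=\mathcal S_{s_j}R_{t_{j+1}}(x_{j+1})$, where the slice has mass $mL^{-j}$ and $s_j^2=t_j/t_{j+1}$. Note that $1\le s_j\le1+O(|t|^2)$. Large $j$ is the ultraviolet. Write $\lambda_j=g_jt_j^2$ and $a_j=z_jt_j$.

\begin{lemma}\label{flow}
For $(t,g)\in\Omega$ and $J\ge1$, there is a trajectory $(x_j)_{0\le j\le J}$ in $\cB_{n_0}$ with $g_0=g$, $\nu_0=0$, $z_J=0$, $K_J=0$, and
\begin{equation}\label{traj}
|z_j|+|\xi_j|=O(|t_j|),\qquad1/\lambda_j=1/\lambda-\beta j+O(|t_j|^{-1}).
\end{equation}
Each $x_j$ converges as $J\to\infty$. The physical couplings $\lambda_j$, $a_j$, $\nu_jt_j$ are holomorphic functions of $\lambda=gt^2$ alone. Moreover $\|K_j\|=O(|t_j|)$ in $\cB_n$ whenever $|t_j|\le\tau_n$.
\end{lemma}

\begin{proof}
Let $\kappa\in\{3/4,1\}$, and allow boundary data with $|z_J|,\|K_J\|<|t_J|^\kappa$. Take as unknowns $(1/\lambda_j,a_j,y_j)$, in the ball
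\begin{gather*}
|1/\lambda_j-1/\lambda+\beta j|<c|t_j|^{-2},\qquad|a_j|<|t_j|^{5/3},\\
|y_j|<Y_j=b_4\big(|t_j|^3+|t_j|^\kappa(2^{-j}+2^{j-J})\big).
\end{gather*}
Define a map on this ball as follows. Primes denote the image of the data at scale $j+1$ under $R_{t_{j+1}}$.
\begin{itemize}
\item Recompute $1/\lambda_j$ by summing its increments upward from $1/\lambda$, and $a_j$ by summing its increments downward from $z_Jt_J$.
\item Replace $y_j^K$ by $\mathcal S_{s_j}y'^K$, and $y_{j+1}^\nu$ by $y_{j+1}^\nu+L^{-2}(s_j^2y_j^\nu-y'^\nu)$.
\item Take $y_J^K$ and $y_0^\nu$ from the boundary conditions.
\end{itemize}
Its fixed points are the required trajectories.

By \eqref{nf2} the new $y_j$ satisfy $|y_j|\le Y_j/10$ if $b_4$ is large. By \eqref{nf1} the other two new deviations are bounded by
\[
O(1)\sum_{k\le j}\frac{Y_k}{|t_k|^2}=O(|t_j|^{\kappa-2}),\qquad
|t_J|^{1+\kappa}+O(1)\sum_{k>j}|t_k|Y_k=O(|t_j|^{1+\kappa}).
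\]
So for small $|t|$ this holomorphic map sends the ball into the concentric ball one tenth as large. There it is a contraction, by Cauchy's estimate. It has a unique fixed point, which is holomorphic in the data. With $\kappa=1$ we obtain \eqref{traj}.

Let $J'>J$. The trajectory for $J'$, restricted to $j\le J$, is the fixed point for $\kappa=3/4$ with data $O(|t_J|)$. The allowed data have size $|t_J|^{3/4}$. By the Schwarz lemma it differs from the trajectory for $J$ by $O(|t_J|^{1/4})$. This proves convergence.

If the ratios $t_j/t$ are frozen, the fixed point is locally holomorphic in $(t,g)$. Now multiply the $t_j$ by positive factors close to one, keeping them monotone, and keep the bare physical couplings. All the physical couplings are unchanged, so they stay in the ball. The $y_j^K$ also stay in it, by \eqref{nf2} and downward induction. By uniqueness the physical couplings do not depend on these choices. Since the fibers of $(t,g)\mapsto gt^2$ in $\Omega$ are connected, they are holomorphic functions of $\lambda$.

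Finally, Lemma \ref{step} gives $\|K_j\|\le\|K_{j+1}\|/100+O(|t_{j+1}|)$ in $\cB_n$ as long as $|t_j|\le\tau_n$. This proves the last claim, which passes to the limit $J\to\infty$.
\end{proof}

We define the bare parameters by $\lambda_b^J=g_Jt_J^2$ and $\mu_b^J=L^{2J}\nu_Jt_J$. The asymptotics of $\lambda_b^J$ in Theorem \ref{main} follow from \eqref{cone} and \eqref{traj}.

\section{Connected functions and their decay}

By \eqref{cont} and Lemma \ref{step}(i), the logarithm in Theorem \ref{main} is $\frac12\langle f,C_\Lambda f\rangle+\cW(x_0,\sqrt t\,C_\Lambda f)$, where
\[
\cW(x,\chi)=\log\frac{\E(I\circ K)(\chi+\zeta)}{\E(I\circ K)(\zeta)}
\]
and $\zeta$ is the last field.

\begin{lemma}\label{last}
Let $x$ be as in Lemma \ref{step}, let $|t|\le\tau_n$, and let $\|K\|,\|\chi\|_1<c$. For each of the three expectations, $\cW$ is well defined, holomorphic in $(t,x,\chi)$, and bounded uniformly in $\ell$ and $n$. It converges as $\ell\to\infty$, and it changes by $O(e^{-cn})$ when the expectation is changed. Its derivatives in $\chi$ at $0$ satisfy \eqref{decay}.
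\end{lemma}

\begin{proof}
Write $I(B)=1+(I(B)-1)$. Then $I\circ K$ is a sum over families of disjoint \emph{pieces} $X$, each carrying a factor $F_X$. A piece is either a connected polymer with $F_X=K(X)$, or a block with $F_X=I(X)-1$. Pieces of the first kind may not touch each other. Expand each factor over sets $T$ of cells:
\[
F_X(\chi+\zeta)=\sum_TF_{X,T},\qquad
F_{X,T}=\sum_{T'\subset T}(-1)^{|T\setminus T'|}F_X\Big(\chi+\sum_{\alpha\in T'}\zeta_\alpha\Big).
\]

Put $q_\alpha=b_5|\sigma|_\alpha e^{-2\delta d(X,\alpha)}$, with $b_5$ large. When $q_\alpha\le1$, multiply $\zeta_\alpha$ by a complex variable $u_\alpha$ with $|u_\alpha|\le1/q_\alpha$. By \eqref{cell} we have $\|\chi+\sum u_\alpha\zeta_\alpha\|_X\le1$. The Schwarz lemma in $u_\alpha$ then gives a factor $2q_\alpha$. When $q_\alpha>1$ the same factor is trivial. For any fixed $\eta>0$,
\[
2q_\alpha\le\eta\,e^{-\delta d(X,\alpha)}\exp\big(O_\eta(1)|\sigma|_\alpha^2e^{-2\delta d(X,\alpha)}\big).
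\]
Now use the second line of \eqref{shift} and the disjointness of the pieces. We get
\[
\prod_i|F_{X_i,T_i}|\le\exp\Big(O_\eta(\rho^2)\sum_{\alpha\in\cup T_i}|\sigma|^2_\alpha\Big)
\prod_i\Big[b(X_i,T_i)\prod_{\alpha\in T_i}\eta\,e^{-\delta d(X_i,\alpha)}\Big].
\]
Here $b=\|K\|e^{b_2|X|}/\cA(X)$ for pieces of the first kind. For the second kind, $b=O(1)$ if $T\neq\emptyset$, and $b=O(\|\chi\|_X)$ if $T=\emptyset$. If $c_1$ is small in terms of $\eta$, Lemma \ref{measure}(b) replaces the exponential by $1.001^{|\cup T_i|}$ in the expectation.

The support of $(X,T)$ consists of $X$ and the blocks containing the cells of $T$. Group together the pairs whose supports touch. The expectation factorizes over the groups. We obtain a gas of mutually non-touching sets $Y$ of blocks, with activities $\varrho(Y)$.

Every pair carries a small factor $\|K\|$, $\eta$ or $\|\chi\|_X$. Its sum over $T$ costs $e^{O(\eta)|X|}$, even with the extra weight $e^{4|T|+\frac\delta2\sum_Td(X,\alpha)}$. Its sum over connected $X$ converges because $A$ is large. Summing over a spanning tree of each group, we find that
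\[
\sup_B\sum_{Y\ni B}|\varrho(Y)|\,e^{2|Y|+c\diam Y}
\]
is as small as we wish. This holds with a majorant for $\varrho$ which is uniform in $\sup_B\|\chi\|_B<c$.

By the Koteck\'y--Preiss theorem \cite{KP}, the partition function of such a gas is the exponential of a sum over clusters. The clusters containing a given block are absolutely summable with the weight $e^{c\diam}$. Each cluster term is holomorphic in the restriction of $\chi$ to its support. The Schwarz lemma gives $|\cW|\le O(\|\chi\|_1)$, and Cauchy's estimate gives \eqref{decay}.

Each term converges as $\ell\to\infty$, hence so does the sum. A change of expectation changes $\varrho$ by $O(e^{-cn})$ times its majorant. By holomorphy in $\varrho$, it changes $\cW$ by $O(e^{-cn})$.
\end{proof}

The function $\cW$ is Lipschitz in $(x,\chi)$, uniformly in $\ell$, and both $x_0$ and $C_\Lambda f$ converge as $J\to\infty$. So the joint limit $W$ exists, and it is holomorphic as a bounded limit of holomorphic functions. It satisfies \eqref{decay} because $C$ decays exponentially. This proves Theorem \ref{main}, except for Euclidean invariance and \eqref{four}. These will follow from Theorem \ref{borel}.

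\section{Borel summability}

\noindent{\bf Definition.}
{\it A Gevrey family is a uniformly bounded sequence of holomorphic functions $f_n(v)$, of one or two variables, on polydisks $|v|<c/n$, such that $f_{n+1}-f_n=O(e^{-cn})$.}

\medskip
We write $\hat f_{<N}$ for the terms of degree less than $N$ in a formal series $\hat f$.

\begin{lemma}\label{family}
The Taylor coefficients of a Gevrey family converge to those of a series $\hat f$, whose coefficients of degree $k$ are at most $O(1)^{k+1}k!$. For all $N$, on a smaller polydisk $|v|<c/n$,
\begin{equation}\label{fam}
|f_n(v)-\hat f_{<N}(v)|\le O(1)^{N+1}N!\,|v|^N+O(e^{-cn}).
\end{equation}
\end{lemma}

\begin{proof}
Write $f_n$ as a telescoping sum of differences $d_i$, the first difference being the first member of the family. By Cauchy's estimate, the coefficients of degree $k$ of $d_i$ are $O(e^{-ci})(i/c)^k$. Also $\sum_ie^{-ci}i^k\le O(1)^{k+1}k!$. This proves the first claim.

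The difference in \eqref{fam} consists of the Taylor remainders of the $d_i$ with $i\le n$, and the Taylor polynomials of those with $i>n$. These are bounded by $O(e^{-ci})(i|v|/c)^N$ and $O(e^{-ci})[1+(i|v|/c)^N]$ respectively. Summing over $i$ gives \eqref{fam}.
\end{proof}

Taking $N=n$, we see that $f_n-\hat f_{<n}=O(e^{-cn})$ on a smaller polydisk. Conversely, if a series obeys the bounds $O(1)^{k+1}k!$, then its truncations $\hat f_{<n}$ form a Gevrey family.

\subsection{Trajectories over finitely many scales}

Let $n$ be large and put $\tau=(c_2/n)^{1/2}$, with $c_2$ small. A \emph{window} is an interval $[j_-,j_+]$ of length at most $2n$, with a marked scale $j_0$. We use two kinds, both with $j_0=0$: the massless window $[-n,n]$, and the massive windows $[0,J]$, $J\le n$, with masses $mL^{-j}$. On a window consider the problem
\begin{equation}\label{window}
x_j=R_t^n(x_{j+1}),\qquad p_{j_0}=(g,z),\qquad\nu_{j_-}=0,\qquad K_{j_+}=0 .
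\end{equation}

\begin{lemma}\label{win}
(a) For $g$ near $G_0$, $|z|<\tau^{3/4}$ and all complex $|t|<\tau$, problem \eqref{window} has a holomorphic solution with a graded Taylor series. It satisfies $g_j=g+O(c_2)$, $z_j=z+O(\tau)$ and $\xi_j=O(\tau)$.

(b) Let two sequences satisfy the recursion in \eqref{window} up to errors $\eta$, and have the same $p_{j_0}$. Suppose that their $z_j,\xi_j$ are small and their $g_j$ lie in a compact subset of $G$. Then their difference satisfies
\[
|\delta x_j|\le O(1)\,2^{|j-j_0|}\big(\eta+2^{j_0-j_+}\|\delta K_{j_+}\|+2^{j_--j_0}|\delta\nu_{j_-}|\big).
\]
\end{lemma}

\begin{proof}
(a) Repeat the fixed point argument of Lemma \ref{flow}, now summing the increments of $p$ from $j_0$. Use the ball
\[
|g_j-g|<c,\qquad|z_j-z|<\tau^{2/3}/2,\qquad|y_j|<b_4\big(\tau^3+\tau2^{j_--j}+\tau2^{j-j_+}\big).
\]
By \eqref{nf1}, the total change of $g$ is $O(n\tau^2+\tau)$ and that of $z$ is $O(n\tau^3+\tau)$. So the argument applies. At $t=0$ the solution is $(p,0)$. At each order in $t$ we solve first for $K$, then for $\nu$ and $p$, by finitely many operations which preserve the grading.

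(b) Let $\mathsf a$ and $\mathsf b$ be the suprema of $2^{-|j-j_0|}|\delta p_j|$ and $2^{-|j-j_0|}|\delta\xi_j|$. Let $\eta'$ be the bracket in the statement. The derivative of $R_t^n$ is within $o(1)$ of the triangular one in Lemma \ref{step}(ii). Solving for $\delta p$ from $j_0$, for $\delta K$ downward, and for $\delta\nu$ upward, we get
\[
\mathsf a\le O(\mathsf b)+o(1)\mathsf a+O(\eta'),\qquad
\mathsf b\le\mathsf b/10+o(1)\mathsf a+O(\eta').
\]
Hence $\mathsf a+\mathsf b=O(\eta')$.
\end{proof}

By the grading, the physical couplings along a window are power series in $\lambda=gt^2$ and $a=zt$. Cauchy's estimate in $(t,z)$ at $g=1$ shows that these series converge on
\begin{equation}\label{poly}
|\lambda|<\tau^2/2,\qquad|a|<\tau^{7/4}/2 .
\end{equation}
It also shows that bounds valid for $|t|<\tau$, $|z|<\tau^{3/4}$ remain valid on \eqref{poly}, up to a constant. The same applies to
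\[
\cW^{n,J}(\lambda,a)=\cW(x_0,\sqrt t\,Cf),
\]
computed in infinite volume with $\E^n_t$ and the massive window $[0,J]$.

Let $F^n(\lambda,a)=(\lambda_1,a_1)$ be the couplings at scale $1$ in the massless window. By Lemmas \ref{step}(iv), \ref{last} and \ref{win}(b), both $F^n$ and $\cW^{n,n}$ are Gevrey families. Call their series $\hat F=(\hat F^\lambda,\hat F^a)$ and $\hat\cW$.

At the center of the massless window we have $y=O(\tau^3)$. So \eqref{nf1} gives $g_1-g-\beta t^2g^2=O(\tau^3)$ and $z_1-z=O(\tau^3)$. By Cauchy's estimate, the coefficient of $t^kz^i$ in these expressions tends to zero as $n\to\infty$ if $k+3i/4<3$. Therefore, for some constant $\gamma'$,
\begin{equation}\label{Fhat}
\hat F(\lambda,a)=(\lambda+\beta\lambda^2,\ a+\gamma'\lambda^2)+\text{terms of degree at least three}.
\end{equation}

\subsection{The wave function constant}

From now on $(\lambda_j,a_j)$ denotes the true trajectory with $J=\infty$. The constant $a_0$ is a slowly convergent sum over all scales, so no window determines it. We compute it from an invariant curve of $\hat F$.

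\begin{lemma}\label{curve}
There is a series $\hat U(\lambda)=\sum_{k\ge1}U_k\lambda^k$, with $|U_k|\le O(1)^kk!$, and a constant $\epsilon_2>0$, such that uniformly in $\lambda\in\Sigma$
\[
a_j=\hat U_{<n(j)}(\lambda_j)+O(e^{-cj}),\qquad n(j)=\lfloor\epsilon_2j\rfloor .
\]
\end{lemma}

\begin{proof}
We solve $\hat F^a(\lambda,U)=U(\lambda+q)$, where $q=\hat F^\lambda(\lambda,U)-\lambda$. This can be written as
\begin{equation}\label{Ueq}
U'=\frac{\hat F^a(\lambda,U)-U}{q}-\sum_{i\ge2}\frac{q^{i-1}U^{(i)}}{i!},\qquad U(0)=0 .
\end{equation}
By \eqref{Fhat}, each iteration of \eqref{Ueq} fixes one more coefficient. So there is a unique formal solution $\hat U$.

Consider \eqref{Ueq} modulo $\lambda^N$, with the norm $\sum|f_k|s^k$ and $s=c/N$. Suppose that $\|U'\|\le|\gamma'|/\beta+1$. The terms of $\hat F(\lambda,U)$ coming from degrees $3$ to $N+1$ have norm $O(s^3)$. So the fraction is $\gamma'/\beta+O(s)$. Since $\|q\|=O(s^2)$ and $\|U^{(i)}\|\le(N/s)^{i-1}\|U'\|$, the sum is $O(Ns)$. For small $c$ the bound on $\|U'\|$ is therefore reproduced. Hence $|U_N|\le O(1)s^{1-N}\le O(1)^NN!$.

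Let $j$ be large, let $\epsilon_2$ be small, and put $n=n(j)$. On $[j-n,j+n]$, use $\mathcal S_s$ with $s\ge1$ close to $1$ to express the true trajectory with the single variance $t_{j-n}$. Since $|t_{j-n}|^2=O(1/j)$, this variance is much smaller than $\tau$. By Lemmas \ref{flow} and \ref{step}(iv), the trajectory is small in $\cB_n$, and it satisfies the massless truncated recursion up to $O(e^{-cn})$. Lemmas \ref{win}(b) and \ref{family} give
\[
(\lambda_{j+1},a_{j+1})=\hat F_{<n}(\lambda_j,a_j)+O(e^{-cj}).
\]

Put $\Psi_n=\hat F^a_{<n}-\hat U_{<n}\circ\hat F_{<n}^\lambda$. The functions $\Psi_n(\lambda,\hat U_{<n}(\lambda))$ form a Gevrey family with zero series, so they are $O(e^{-cn})$ for $|\lambda|<c/n$. Where $\lambda,a=O(1/j)$, we have $\partial_a\Psi_n=1+O(j^{-2})$ by \eqref{Fhat}. Hence $d_j=a_j-\hat U_{<n(j)}(\lambda_j)$ satisfies
\[
d_{j+1}=(1+O(j^{-2}))\,d_j+O(e^{-cj}).
\]
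By \eqref{traj}, $d_j\to0$. Summing from infinity gives $d_j=O(e^{-cj})$.
\end{proof}

\subsection{Proof of Theorem \ref{borel}}

Take the massive window $[0,n]$ and the scale $j=\lfloor\epsilon_3n\rfloor$, with $\epsilon_3$ small. Denote the couplings of the window at this scale by $\lambda_j^n(\lambda,a)$ and $a_j^n(\lambda,a)$. On \eqref{poly}, Lemma \ref{win}(a) gives
\[
\Phi_n(\lambda,a):=a_j^n-\hat U_{<n(j)}(\lambda_j^n)=a+O(\tau^2).
\]
So $\Phi_n$ has a unique zero $a=A_n(\lambda)=O(\tau^2)$, which is holomorphic in the full disk $|\lambda|<\tau^2/2$. Also $\partial_a\Phi_n=1+O(\tau^{1/4})$ for $a=O(\tau^2)$.

Now let $\lambda\in\Sigma$ with $|\lambda|<c/n$. Then $t_k=t$ for $k\le n$. Compare the true trajectory with the solution of \eqref{window} for the data $(\lambda,a_0)$. Both have $\nu_0=0$. By Lemma \ref{win}(b), they differ by $O(e^{-cn})$ at all scales up to $j$, provided $\epsilon_3$ is small. Lemma \ref{curve} then gives $\Phi_n(\lambda,a_0)=O(e^{-cn})$. With Lemma \ref{last} we conclude that
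\begin{equation}\label{approx}
\begin{split}
a_0(\lambda)&=A_n(\lambda)+O(e^{-cn}),\\
W(\lambda;f)&=\tfrac12\langle f,Cf\rangle+\cW^{n,n}(\lambda,A_n(\lambda))+O(e^{-cn}).
\end{split}
\end{equation}

The approximants are bounded in a disk of radius $c/n$. By \eqref{approx}, consecutive ones differ by $O(e^{-cn})$ on a fixed sector of this disk. By the two constants theorem, they differ by $O(e^{-c'n})$ on the disk of half the radius. So they form Gevrey families. Apply \eqref{fam} with $n=\lfloor c/|\lambda|\rfloor$, and use $e^{-c/|\lambda|}\le O(1)^NN!|\lambda|^N$. After decreasing $r$, this proves \eqref{gevrey}, with the series
\[
\sum_kW_k\lambda^k=\tfrac12\langle f,Cf\rangle+\hat\cW(\lambda,\hat A(\lambda)),\qquad\hat A(0)=0 .
\]

It remains to identify $\hat\cW$. By Lemma \ref{step}(i) and the condition $K_J=0$, the function $\cW^{n,J}$ is exactly the normalized logarithm of an integral with cutoff $L^J$. This integral has truncated Gaussian modes, background field $Cf$, and a local interaction $\phi^4$, $(\nabla\phi)^2$, $\phi^2$. The three bare couplings are real power series in $(\lambda,a)$ without constant term. By the grading, the first is $\lambda$ plus terms of degree at least two.

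For $n\ge J$, Lemmas \ref{win}(b) and \ref{last} give $\cW^{n+1,J}-\cW^{n,J}=O(e^{-cn})$ on polydisks of radius $c/n$, uniformly in $J$ and in the volume. The bare couplings obey the same bound with a constant depending on $J$.

Let $n\to\infty$ at fixed $J$. The truncated moments tend to Gaussian moments. So the Taylor coefficients of $\cW^{n,J}$ tend to those of the connected Feynman series with cutoff $L^J$ and the limiting bare series. At degree $k$ they differ from those of $\cW^{J,J}$ by $O_k(e^{-cJ})$. Hence these Feynman series converge to $\hat\cW$ as $J\to\infty$. Their coefficients are uniformly bounded holomorphic functions of the background, so replacing $Cf$ by $C_{L^J}f$ does not change the limit. Substituting $a=\hat A(\lambda)$ completes the proof of Theorem \ref{borel}. \qed

\medskip
The first order of the series gives \eqref{four}. Each Feynman coefficient is Euclidean invariant, because $C_\Lambda$ is. By the uniqueness in Watson's theorem, so are the $S_k$. This completes the proof of Theorem \ref{main}. \qed

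\section{Further topics}

\subsection{The negative axis}

For real $f$ the coefficients $W_k(f)$ are real. So \eqref{gevrey} gives $\Im W=O(e^{-c/|\lambda|})$ on the negative axis. Complex conjugation yields a second theory, continued through the lower half-plane, and Borel summability in the directions $-\pi+\epsilon<\arg u<-\pi/2-\epsilon$. One expects the two theories to differ by instanton terms, as for a metastable vacuum. We do not claim reflection positivity, and there is no conflict with \cite{ADC}.

\subsection{Other schemes and directions}

Our renormalization conditions are $\lambda_0=\lambda$ and $\nu_0=0$, and the field is normalized as the bare field. The gradient counterterm in Theorem \ref{borel} is needed only order by order, since the true running coupling $a_j$ tends to zero. This scheme depends on $L$, hence on $\epsilon$. We have not carried out the finite renormalization to zero momentum subtraction.

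Our results also say nothing about the Borel transform at large $u$ with $\Re u\ge0$, where the ultraviolet renormalons are expected.

\begin{thebibliography}{99}
\bibitem{MR} J. Magnen and V. Rivasseau, Constructive $\phi^4$ field theory without tears, Ann. Henri Poincar\'e 9 (2008) 403.
\bibitem{ADC} M. Aizenman and H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models, Ann. of Math. 194 (2021) 163.
\bibitem{GK1} K. Gaw\c edzki and A. Kupiainen, Massless lattice $\phi^4_4$ theory: rigorous control of a renormalizable asymptotically free model, Commun. Math. Phys. 99 (1985) 197.
\bibitem{FMRS} J. Feldman, J. Magnen, V. Rivasseau and R. S\'en\'eor, Construction and Borel summability of infrared $\Phi^4_4$ by a phase space expansion, Commun. Math. Phys. 109 (1987) 437.
\bibitem{Sym} K. Symanzik, A field theory with computable large-momenta behaviour, Lett. Nuovo Cimento 6 (1973) 77.
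\bibitem{Rom} P. Romatschke, A loophole in the proofs of asymptotic freedom and quantum triviality, arXiv:2310.18414.
\bibitem{Rag} A. Ragin, Could four-dimensional $\phi^4$ theory exist beyond the usual triviality arguments?, arXiv:2610.12672.
\bibitem{tH} G. 't Hooft, Rigorous construction of planar diagram field theories in four dimensional Euclidean space, Commun. Math. Phys. 88 (1983) 1.
\bibitem{Riv} V. Rivasseau, Construction and Borel summability of planar 4-dimensional Euclidean field theory, Commun. Math. Phys. 95 (1984) 445.
\bibitem{GK2} K. Gaw\c edzki and A. Kupiainen, Non-trivial continuum limit of a $\phi^4_4$ model with negative coupling constant, Nucl. Phys. B 257 (1985) 474.
\bibitem{dCR} C. de Calan and V. Rivasseau, Local existence of the Borel transform in Euclidean $\Phi^4_4$, Commun. Math. Phys. 82 (1981) 69.
\bibitem{DFR} F. David, J. Feldman and V. Rivasseau, On the large order behaviour of $\Phi^4_4$, Commun. Math. Phys. 116 (1988) 215.
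\bibitem{Kop} C. Kopper, On the local Borel transform of perturbation theory, arXiv:0902.2483.
\bibitem{BY} D. Brydges and H.-T. Yau, Grad $\phi$ perturbations of massless Gaussian fields, Commun. Math. Phys. 129 (1990) 351.
\bibitem{BMS} D. Brydges, P. K. Mitter and B. Scoppola, Critical $(\Phi^4)_{3,\epsilon}$, Commun. Math. Phys. 240 (2003) 281.
\bibitem{BS} D. Brydges and G. Slade, A renormalisation group method. V. A single renormalisation group step, J. Stat. Phys. 159 (2015) 589.
\bibitem{BBS} R. Bauerschmidt, D. Brydges and G. Slade, Structural stability of a dynamical system near a non-hyperbolic fixed point, Ann. Henri Poincar\'e 16 (2015) 1033.
\bibitem{Bau} R. Bauerschmidt, A simple method for finite range decomposition of quadratic forms and Gaussian fields, Probab. Theory Relat. Fields 157 (2013) 817.
\bibitem{Bal} W. Balser, From Divergent Power Series to Analytic Functions, Lecture Notes in Math. 1582, Springer, 1994.
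\bibitem{Boas} R. P. Boas, Entire Functions, Academic Press, 1954.
\bibitem{KP} R. Koteck\'y and D. Preiss, Cluster expansion for abstract polymer models, Commun. Math. Phys. 103 (1986) 491.
\end{thebibliography}

\end{document}
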